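# Splitting schemes of every order for the Navier–Stokes equations on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q$ we construct a scheme of order $q$ for the no-slip Navier–Stokes equations. Each step needs one scalar Helmholtz solve per velocity component and one Poisson solve. The scheme is unconditionally stable for the Stokes problem, uniformly in time. For the Navier–Stokes equations it converges with order $q$ in the $H^1$ norm of the velocity and the $L^2$ norm of the pressure, with no CFL condition. The results hold on every bounded Lipschitz domain, and for standard $C^0$ finite elements on polytopes. The best previous theorem for such schemes, due to Huang and Shen, covers orders up to four, on $C^3$ domains, without space discretisation. We also answer their question about polygons: their third-order scheme is unstable on every triangle, and their fourth-order scheme is unstable on the square.

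## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded connected Lipschitz domain. Consider
$$u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{1}$$
Projection and consistent splitting methods replace the saddle-point problem of each time step by scalar Helmholtz and Poisson problems. It is a long-standing problem to make them both unconditionally stable and of high order [GMS, HS2].

### Previous results

- For the second-order rotational pressure-correction method, Guermond and Shen [GS2] proved order $3/2$ for the velocity in $H^1$ and the pressure in $L^2$. Consistent splitting [GS1, JL] was introduced to remove this loss.
- Liu, Liu and Pego [LLP] proved stability of a first-order scheme on $C^3$ domains, also with $C^1$ elements. They used a commutator estimate that can fail at corners [CP].
- Using that estimate, Huang and Shen proved stability and convergence for order 2 [HS1] and orders 3 and 4 [HS2]. These results are semidiscrete and need a $C^3$ boundary. The concluding section of [HS2] leaves open both $C^0$ finite elements and polygonal domains.
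- Pacheco [P] proved stability of a second-order auxiliary-variable variant with standard elements. He left the error analysis and order three open.

Artificial compressibility methods can reach any order and are unconditionally stable for the Stokes problem [GM]. They use a chain of velocity problems in each step, whose length grows with the order.

### New results

1. Theorems 1 and 2 remove the three restrictions in [HS2]. They allow every order, every Lipschitz domain, and $C^0$ elements on shape-regular meshes. The exact solution needs only $H^1\times L^2$ regularity in space.
2. Theorem 3 shows that the third- and fourth-order theorems of [HS2] do not extend to polygons. It also gives an order barrier: no fixed consistent splitting scheme of the form (8) below with pressure extrapolation of order at least three is stable on all polygons. The coefficients must therefore depend on the domain. Ours depend on it only through a lower bound for an inf-sup constant.

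### The idea

Cano and Moreta [CM] avoid order reduction in exponential Runge–Kutta methods without adding stages. They give each subproblem a Taylor expansion of the true boundary values. Coefficients that the data do not provide are obtained by numerical differentiation of the computed solution, and summation by parts sharpens the global error. The feedback from numerical differentiation costs them a CFL condition.

In (1) the unavailable boundary value is $\partial_np=n\cdot(f+\nu\Delta u)$. Since the pressure solves a Poisson problem, predicting this value amounts to predicting the pressure. High-order extrapolation of it goes back to [KIO].

We carry a discrete Taylor expansion of the pressure, and we control the feedback by damping the update of its coefficients. The damping makes a dichotomy hold at every temporal frequency. Either the scheme is a small perturbation of the coupled problem, or its quadratic form takes values in a sector of opening less than $\pi$. No commutator estimate or elliptic regularity is needed.

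Damped extrapolation with one parameter ($\gamma=\varepsilon$ below) appears in the IMEX schemes of Rosales, Seibold, Shirokoff and Zhou [RSSZ]. The sequel [SSZ] observes that stability for incompressible flow can depend on the domain. Our dichotomy uses two scales, $\varepsilon\ll\gamma$. The use of generating functions follows Lubich [Lu].

## 2. The method and the theorems

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product.

### Spaces

We treat two settings together.

**(S)** $V=H^1_0(\Omega)^d$ and $Q=L^2_0(\Omega)$, the functions of mean zero.

**(FE)** $\Omega$ is a polytope with a shape-regular family of simplicial meshes, with local mesh size $h$. The space $Q$ consists of the continuous piecewise polynomials of degree $\ell\ge1$ with mean zero. The finite element space $V\subset H_0^1(\Omega)^d$ has a Fortin operator $\Pi:H_0^1(\Omega)^d\to V$:
$$(\operatorname{div}(v-\Pi v),r)=0\ \ (r\in Q),\qquad \|\nabla\Pi v\|\le C\|\nabla v\|,\qquad \|v-\Pi v\|\le C\|h\nabla v\|.$$
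Examples are the MINI element [MSW] and the $P_2/P_1$ Taylor–Hood element when every simplex has an interior vertex [DST].

Let $W=Q\cap H^1$. Define $D:V\to Q$, $A:V\to V'$ and $N:Q\to W$ by
$$(Dv,r)=(\operatorname{div}v,r),\qquad \langle Au,v\rangle=(\nabla u,\nabla v),\qquad (\nabla Ng,\nabla r)=(g,r),$$
with test functions in $Q$, $V$ and $W$ respectively. The operator $N$ is self-adjoint and nonnegative on $Q$. Integration by parts gives
$$\|Dv\|\le\|\nabla v\|,\qquad (NDv,Dv)=\|\nabla NDv\|^2\le\|v\|^2. \tag{2}$$

**Lemma 1.** *There is $\beta\in(0,1]$, independent of the mesh, such that every $g\in Q$ equals $Dv$ for some $v\in V$ with*
$$\beta\|\nabla v\|\le\|g\|,\qquad \beta\|v\|\le\|\nabla Ng\|.$$

*Proof.* In case (S), this says that the Bogovskiĭ right inverse of the divergence is bounded $L^2_0\to H^1_0$ and $(H^1\cap L^2_0)'\to L^2$. This is known on bounded Lipschitz domains; see [MSW, §3.1] and [GHH].

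In case (FE), let $I$ be a Scott–Zhang projection onto continuous piecewise polynomials of degree $\ell$, defined by element integrals. It is stable in $L^2$ and in the $H^1$ seminorm. Put $\tilde g=I^*g$. Then $\tilde g$ has mean zero, $(\tilde g,r)=(g,r)$ for $r\in Q$, and
$$\|\tilde g\|\le C\|g\|,\qquad |(\tilde g,r)|=|(\nabla Ng,\nabla Ir)|\le C\|\nabla Ng\|\|\nabla r\|\quad(r\in H^1).$$
Case (S) gives $v_0$ with $\operatorname{div}v_0=\tilde g$, $\|\nabla v_0\|\le C\|g\|$ and $\|v_0\|\le C\|\nabla Ng\|$.

Let $v_1$ be the Clément interpolant of $v_0$ with zero boundary values, corrected by polynomial element bubbles so that it has the same element moments as $v_0$ up to degree $\ell-1$. By scaling, $\|v_1\|\le C\|v_0\|$ and $\|\nabla v_1\|\le C\|\nabla v_0\|$. Also $(v_1-v_0,\nabla r)=0$ for $r\in Q$.

Then $v=\Pi v_1$ satisfies $Dv=g$ and $\|\nabla v\|\le C\|g\|$. The local inverse inequality gives $\|v\|\le\|v_1\|+C\|h\nabla v_1\|\le C\|v_1\|$. ∎

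### The time derivative

Let $\tau$ be the step size. The letter $\zeta$ denotes both a complex variable and the shift $(\zeta x)^n=x^{n-1}$. Throughout, $z=1-\zeta$.

Put $\partial_\tau=\delta(\zeta)/\tau$, where $\delta(\zeta)=\sum_{j=0}^k\delta_j\zeta^j$ is a real polynomial such that, for some $\alpha\in(0,\pi/4]$,
$$\delta(\zeta)=\sum_{j=1}^q\frac{z^j}{j}+O(z^{q+1}),\qquad \delta(\zeta)\neq0\ \text{ and }\ |\arg\delta(\zeta)|\le\pi-2\alpha\quad(|\zeta|\le1,\ \zeta\ne1). \tag{3}$$
For $q\le6$ one can take the usual BDF formula [HW].

$A(\alpha)$-stable multistep methods of every order are known [GrS]. Here is an explicit formula satisfying (3). Let $M=4^q$, $\varphi=M^{-1}\sum_{j=0}^{M-1}\zeta^j$, and
$$\delta=z+\bigl(1-(1-\varphi)^{q-1}\bigr)\sum_{j=2}^q z^j/j .$$
It has order $q$ because $1-\varphi=O(z)$. On the closed unit disc, $|\varphi|\le1$ and $|z\varphi|\le2/M$. Hence $|\delta/z-1|\le2^{q-1}2^{q-2}|z\varphi|\le1/4$, and (3) holds with $\alpha=\pi/6$.

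For any $\delta$ satisfying (3), we have $k\ge q$ and $\delta_0>0$. Moreover $\delta=z\tilde\delta$, where $\tilde\delta(1)=1$ and $\tilde\delta$ has no zero in the closed disc. So there is $L\ge1$ with $|\arg\delta|\le\pi/2+L|z|$ on that disc. Fix
$$m=\sin\frac\alpha2,\quad \gamma=\frac{\alpha}{16L},\quad w_*=\frac{m^2\beta^2}{8},\quad z_*=\frac{\gamma w_*}{4},\quad 0<\varepsilon\le\frac{\alpha z_*^2}{8q}. \tag{4}$$
Define $\kappa_1,\dots,\kappa_q$ by
$$1+\sum_{j=1}^q\kappa_j\xi^j=(1+\gamma\xi)(1+\varepsilon\xi)^{q-1}.$$
These numbers do not depend on $\tau$, $\nu$ or the mesh size.

### The scheme

Put $t_n=(n+k)\tau$. The starting values are $u^{-k},\dots,u^{-1}\in V$ and $p^{-q},\dots,p^{-1}\in Q$. Let $\mathcal P$ be the polynomial of degree at most $q-1$ that interpolates the starting pressures. For $0\le j<q$, let $y_j^0$ be its $j$-th forward difference at $t_0$. Set $y_q^n=0$ for all $n$.

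For $n\ge0$, put $p_*^n=y_0^n$ and compute
$$
\begin{aligned}
&\partial_\tau u^n+\nu Au^n-D^*p_*^n=F^n\quad\text{in }V',\\
&\chi^n=-ND\,\partial_\tau u^n-\nu Du^n,\qquad p^n=p_*^n+\chi^n,\\
&y_j^{n+1}=y_j^n+y_{j+1}^n+\kappa_{j+1}\chi^n,\qquad 0\le j<q .
\end{aligned} \tag{5}
$$
For (1) we take
$$F^n=f(t_n)-B(\hat u^n,\hat u^n),\qquad B(v,v')=(v\cdot\nabla)v',\qquad \hat u=(1-z^q)u. \tag{6}$$
The extrapolation $\hat u^n$ uses only earlier steps.

The first line of (5) consists of $d$ scalar Helmholtz problems for the spaces named above. The second is one Poisson problem, plus the usual pressure mass-matrix solve in case (FE). The $y_j^n\approx\tau^j\partial_t^jp(t_n)$ are the discrete Taylor coefficients. The undamped choice $\gamma=\varepsilon=1$ gives the consistent splitting of [GS1].

We can eliminate the $y_j$. For $n<0$, set $\chi^n=0$ and let $y_j^n$ be the forward differences of $\mathcal P$ at $t_n$. The last line of (5) then holds for all integers $n$. It gives $z^qp_*=\sum_j\kappa_j\zeta^jz^{q-j}\chi$, that is,
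$$z^qp_*=(\sigma-z^q)\chi,\qquad \sigma(\zeta)=(z+\gamma\zeta)(z+\varepsilon\zeta)^{q-1}. \tag{7}$$
Here $p_*^n=p^n$ for $-q\le n<0$.

### Main results

**Theorem 1 (unconditional stability).** *Let $F^n\in L^2$ be given, and let the starting pressures lie in $W$. Put*
$$I_0=\sum_{j=1}^k\|u^{-j}\|+\tau\sum_{j=1}^q\|\nabla p^{-j}\|.$$
*For all $\tau,\nu>0$ and $n\ge0$, the solution of (5) satisfies*
$$\|u^n\|\le C\Bigl(I_0+\tau\sum_{j=0}^n\|F^j\|\Bigr).$$
*If $F=0$, then also $(\nu t_n)^{1/2}\|\nabla u^n\|+t_n\|\partial_\tau u^n\|\le CI_0$. The constant depends only on $q$, $\delta$ and the parameters in (4).*

**Theorem 2 (full order).** *Let $(u,p)$ solve (1), with $u\in C^{q+2}([0,T];H^1_0)$ and $p\in C^{q+1}([0,T];L_0^2)$. Suppose $Du^{n}=0$ for $-k\le n<0$. Define*
$$E_{\rm space}=\max_{0\le j\le2}\ \sup_{t\le T}\ \inf_{v\in V,\,r\in Q}\bigl(\|\nabla(\partial_t^ju-v)\|+\|\partial_t^jp-r\|\bigr),$$
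$$E_{\rm start}=\max_{-k\le n<0}\|\nabla(u^n-u(t_n))\|+\max_{-q\le n<0}\|p^n-p(t_n)\|,$$
*and $E=\tau^q+E_{\rm space}+E_{\rm start}$. There are $E_*>0$ and $C$, independent of $\tau$ and the mesh, such that if $E\le E_*$, then (5)–(6) satisfies*
$$\|\nabla(u^n-u(t_n))\|+t_n^{1/2}\|p^n-p(t_n)\|\le CE\qquad(n\ge0,\ t_n\le T).$$

In case (S), $E_{\rm space}=0$. For $P_2/P_1$ elements and smooth solutions, $E_{\rm space}=O(h_{\max}^2)$. No relation between $\tau$ and $h$ is required. The condition $Du^n=0$ holds for starting values computed by a coupled method.

For the negative result, we work in setting (S) on a convex polygon and put $Z=(H^2\cap H_0^1)^2$. Define the Stokes pressure $Y:Z\to W$ by $(\nabla Yu,\nabla r)=(\Delta u-\nabla\operatorname{div}u,\nabla r)$ for $r\in W$. Consider the consistent splitting schemes
$$\tau^{-1}a(\zeta)u-\nu\Delta b(\zeta)u+\nabla c(\zeta)p=0,\qquad p=\nu Yu, \tag{8}$$
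where $a,b,c$ are real polynomials of degree at most $k$, with $a(0),b(0)>0$ and $c(0)=0$. The schemes of [HS1, HS2] have this form.

Testing (8) with gradients gives
$$(b-c)(\zeta)p=-\bigl(\tau^{-1}a(\zeta)N+\nu b(\zeta)\bigr)Du. \tag{9}$$
The first equation of (8) together with (9) is the *weak form* of the scheme. It makes sense in $H_0^1\times L^2_0$ on any polygon.

Call a scheme *strongly unstable* if there is $\varrho>1$ such that its one-step map $G$ satisfies $\|G^n\|\ge\varrho^n$ for all $n$, $\tau$ and $\nu$. The state space is $Z^k$ for (8) and $(H_0^1\times L_0^2)^k$ for the weak form. Growth like $\varrho^{T/\tau}$ excludes any stability estimate of the kind proved in [HS2].

**Theorem 3 (instability at corners).** *Let $\Omega$ be a polygon with an angle $\omega<\pi$. In each case below the weak form is strongly unstable, and so is (8) if $\Omega$ is convex.*

1. *$b(1)\neq0$, $b-c=O(z^3)$, and $\omega<\omega_0$, where $\omega_0>0$ depends only on $b$ and $c$.*
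2. *Classical extrapolation $b=1$, $c=1-z^q$, with $q\ge3$ and any $\omega$.*
3. *The third-order scheme of [HS2], if $\sin\omega/\omega>5/7$. This includes every triangle.*
4. *The fourth-order scheme of [HS2], if $\sin\omega/\omega>37/77$. This includes every triangle and every rectangle.*

**Scope.** The bound on $\varepsilon$ in (4) has the form $\varepsilon\le c(\delta)\beta^4$. It is sufficient but not optimised. The extrapolation error constant is $1/(\gamma\varepsilon^{q-1})$, so we make no claim of practical efficiency for these parameter values. The constants in Theorem 2 depend on $\nu$, $T$ and the solution.

We use energy norms because the $H^2\times H^1$ norms of [HS2] are unavailable on general Lipschitz domains. Theorem 3 concerns the time-discrete schemes. Its unstable modes come from the corner and need not be resolved by a fixed spatial discretisation, so it does not conflict with the computations on a square in [HS2].

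## 3. The resolvent estimate

Both positive theorems reduce to the following system, for sequences that vanish when $n<0$:
$$\partial_\tau e+\nu Ae-D^*\eta=f,\qquad z^q\eta=-(\sigma-z^q)(N\partial_\tau+\nu)De+g. \tag{10}$$
Here $f^n\in V'$ and $g^n\in Q$ are arbitrary data. Since $\sigma(0)=1$ and $\delta_0>0$, the system has a unique solution, computed step by step.

Complexify all spaces and pass to generating functions. With
$$\lambda=\delta(\zeta)/\tau,\qquad w=z^q/\sigma(\zeta),\qquad C_\lambda=\lambda N+\nu,$$
the system becomes
$$\lambda e+\nu Ae-D^*\eta=f,\qquad w\eta=-(1-w)C_\lambda De+g/\sigma. \tag{11}$$
The operator $C_\lambda$ is the Cahouet–Chabard preconditioner [CC] at a complex parameter.

**Lemma 2 (the dichotomy).** *There is $c_1\in(0,1/2)$ with the following property. Let $\mathcal U$ be the union of the discs $|\zeta-\zeta_0|<c_1|1-\zeta_0|$ over $|\zeta_0|\le1$, $\zeta_0\ne1$. On $\mathcal U$, the functions $\tilde\delta^{\pm1}$ and $\sigma^{\pm1}$ are bounded, $|\arg\lambda|\le\pi-\alpha$, and $0<|w|\le5$. Moreover, at each point of $\mathcal U$,*
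$$|w|\le w_*\qquad\text{or}\qquad|\arg\lambda|+|\arg w|\le\pi-\alpha z_*/8 .$$

*Proof.* First let $|\zeta|\le1$, $\zeta\ne1$, and put $\xi=\zeta/z$. Then $\operatorname{Re}\xi\ge-1/2$, $|\xi|\le1/|z|$, and
$$1/w=(1+\gamma\xi)(1+\varepsilon\xi)^{q-1}.$$
For $0<x\le1$ we have $\operatorname{Re}(1+x\xi)\ge1-x/2\ge1/2$. Estimating the tangent and the cosine of the argument gives
$$|\arg(1+x\xi)|\le\min\Bigl\{\frac{2x}{|z|},\ \frac\pi2-\frac{|z|}{2(|z|+x)}\Bigr\}. \tag{12}$$

If $|z|\le1/(8L)$, the second bound gives $|\arg(1+\gamma\xi)|\le\pi/2-2L|z|$, while $|\arg\lambda|\le\pi/2+L|z|$. If $|z|\ge1/(8L)$, the first bound gives $|\arg(1+\gamma\xi)|\le\alpha$, while $|\arg\lambda|\le\pi-2\alpha$. Since $|z|\le 2$, in both cases
$$|\arg\lambda|+|\arg(1+\gamma\xi)|\le\pi-\alpha|z|/2 .$$
For $|z|\ge z_*$, (12) and (4) therefore give
$$|\arg\lambda|+|\arg w|\le\pi-\frac{\alpha z_*}2+\frac{2q\varepsilon}{z_*}\le\pi-\frac{\alpha z_*}4 .$$

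Next, $|1+\varepsilon\xi|^{q-1}\ge(1-\varepsilon/2)^{q-1}\ge1/2$. Also $|1+\gamma\xi|\ge1/2$, and $|1+\gamma\xi|=|\gamma+(1-\gamma)z|/|z|\ge\gamma/|z|$. Thus $|w|\le\min\{4,2|z|/\gamma\}$. In particular, $|w|\le w_*/2$ when $|z|\le z_*$.

Finally, $\tilde\delta$ and $\sigma$ have no zeros in a neighbourhood of the closed disc. On the disc centred at $\zeta_0$, the ratios $\lambda(\zeta)/\lambda(\zeta_0)$ and $w(\zeta)/w(\zeta_0)$ are therefore $1+O(c_1)$, uniformly in $\zeta_0$. Choose $c_1$ small. ∎

Put $s=|\lambda|$ and define norms on $V$ and $Q$ by
$$\|v\|_s^2=s\|v\|^2+\nu\|\nabla v\|^2,\qquad |r|_s^2=(C_sr,r).$$
Write $\|\cdot\|_{s,*}$ and $|\cdot|_{s,*}$ for their dual norms. By (2), $|Dv|_s\le\|v\|_s$.

**Proposition 3.** *For $\zeta\in\mathcal U$, system (11) has a unique solution. Its velocity $e=R(\zeta)(f,g)$ depends analytically on $\zeta$, and*
$$\|R(\zeta)(f,g)\|_s\le C\bigl(\|f\|_{s,*}+|g|_{s,*}\bigr). \tag{13}$$
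*The constant depends only on $q$, $\delta$ and the parameters in (4).*

*Proof.* Since $1/\sigma$ is bounded, we may rename $g/\sigma$ as $g$. Eliminating $\eta$ gives
$$\mathcal Ae=f+w^{-1}D^*g,\qquad \mathcal A=\lambda+\nu A+(w^{-1}-1)D^*C_\lambda D .$$
Write $U=\|e\|_s$, $P=|\eta|_{s,*}$, $F=\|f\|_{s,*}$ and $G=|g|_{s,*}$.

*Case 1: $|w|\le w_*$.* Since $|\arg\lambda|\le\pi-\alpha$,
$$|\lambda x+y|\ge m(sx+y)\qquad(x,y\ge0).$$
The spectral theorem for $N$ then gives $|C_\lambda^{-1}r|_s\le m^{-1}|r|_{s,*}$. As $|1-w|\ge1/2$, the second equation of (11) yields
$$|De|_s\le2m^{-1}(G+|w|P).$$

By Lemma 1, each $r\in Q$ equals $Dv$ with $\beta\|v\|_s\le|r|_s$. Testing the first equation with this $v$ gives $\beta P\le U+F$. Testing it with $e$ gives
$$mU^2\le FU+P|De|_s\le FU+\frac{2}{m\beta}G(U+F)+\frac m4(U+F)^2 .$$
The last term is at most $\frac m2(U^2+F^2)$. Hence $U\le C(F+G)$.

*Case 2: $|w|>w_*$.* We have
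$$\langle\mathcal Ae,e\rangle=\lambda\bigl[\|e\|^2-(NDe,De)\bigr]+\nu\bigl[\|\nabla e\|^2-\|De\|^2\bigr]+\frac\lambda w(NDe,De)+\frac\nu w\|De\|^2 .$$
By (2), this is a combination of $\lambda$, $1$, $\lambda/w$ and $1/w$ with nonnegative coefficients. These four numbers lie in a sector of opening $|\arg\lambda|+|\arg w|$, which is at most $\pi-\alpha z_*/8$ by Lemma 2. Projecting onto the bisector and using $|w|\le5$ gives
$$|\langle\mathcal Ae,e\rangle|\ge\tfrac15\sin(\alpha z_*/16)\,U^2 .$$
The left side is at most $(F+G/w_*)U$. Again $U\le C(F+G)$.

In both cases, taking $g=0$ shows that $\mathcal A:V\to V'$ is bounded below. Its adjoint is obtained by conjugating $\lambda$ and $w$, so the adjoint is bounded below too. Thus $\mathcal A$ is invertible. It is analytic in $\zeta$, and hence so is its inverse. ∎

The next lemma converts such bounds into bounds in time.

**Lemma 4.** *Let $\Phi$ be analytic on $\mathcal U$ with values in a Banach space. Suppose $\|\Phi(\zeta)\|\le Ms^{-a}$, where $0\le a\le1$. Then its Taylor coefficients at $0$ satisfy $\|\Phi_n\|\le CM\tau\,t_n^{a-1}$.*

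*Proof.* On $\mathcal U$, $s$ is comparable to $|z|/\tau$. For $|\zeta|<1$, Cauchy's estimate on a circle of radius $c_1|z|/2$ gives
$$\|\Phi^{(j)}(\zeta)\|\le CM\tau^a|z|^{-a-j},\qquad j=0,1,2.$$
This proves the claim for $n=0,1$. For $n\ge2$, Cauchy's formula for $\Phi''$ on $|\zeta|=1-1/n$ gives
$$n(n-1)\|\Phi_n\|\le CM\tau^a\int_{-\pi}^{\pi}(n^{-1}+|\theta|)^{-a-2}\,d\theta\le CM\tau^an^{a+1}.$$
Since $t_n$ is comparable to $(n+1)\tau$, the claim follows. ∎

For finitely supported data, the solution of (11) is analytic in the unit disc, and its coefficients solve (10). The solution at step $n$ does not depend on later data. Hence, for all data,
$$e^n=\sum_{j=0}^nR_{n-j}(f^j,g^j). \tag{14}$$

## 4. Proof of Theorem 1

For $f\in L^2$ we have $\|f\|_{s,*}\le s^{-1/2}\|f\|$. For $g\in W$, the identity $(g,r)=(\nabla g,\nabla Nr)$ gives $|g|_{s,*}\le s^{-1/2}\|\nabla g\|$. By (13),
$$s\|R(f,g)\|+(\nu s)^{1/2}\|\nabla R(f,g)\|\le C(\|f\|+\|\nabla g\|).$$
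Lemma 4 with $a=1,\frac12,0$ gives
$$\|R_n(f,g)\|+(\nu t_n)^{1/2}\|\nabla R_n(f,g)\|+t_n\|(\lambda R)_n(f,g)\|\le C\tau(\|f\|+\|\nabla g\|). \tag{15}$$

Set $(e^n,\eta^n)=(u^n,p_*^n)$ and $H^n=\sum_{n<j\le k}\delta_ju^{n-j}$ for $n\ge0$. Extend these sequences by zero to $n<0$. Then $\partial_\tau u^n=\partial_\tau e^n+H^n/\tau$ for $n\ge 0$. By (5) and (7), $(e,\eta)$ solves (10) with
$$f^n=F^n-\frac{H^n}\tau,\qquad g^n=-\sum_{n<j\le q}(-1)^j\binom qjp^{n-j}-\frac1\tau\bigl((\sigma-z^q)NDH\bigr)^n .$$
Both $H^n$ and $g^n$ vanish for $n\ge2k$. By (2), $\|H^n\|+\tau\|\nabla g^n\|\le CI_0$. Also $t_{n-j}\ge t_n/3$ for $0\le j\le\min(n,2k)$. Inserting these facts and (15) into (14) proves all three bounds. ∎

## 5. Proof of Theorem 2

In this section $E\le1$ and $t_n\le T$. Constants may depend on $\Omega$, $\nu$, $T$, the solution and the coefficients of the scheme. Write $\|\cdot\|_{-1}$ for the norm dual to $\|\nabla\cdot\|$ on $V$.

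### Step 0: tools

Hölder's and Sobolev's inequalities give
$$\|B(v,v')\|_{L^{3/2}}\le C\|\nabla v\|\|\nabla v'\|,\qquad \|B(v,v')\|_{-1}\le C\min\{\|v\|_{L^3}\|\nabla v'\|,\ \|\nabla v\|\|v'\|_{L^3}\}. \tag{16}$$
The last bound uses one integration by parts.

We also have $\|v\|_{L^3}\le C\|v\|^{1/2}\|\nabla v\|^{1/2}\le Cs^{-1/4}\|v\|_s$. By duality, $\|f\|_{s,*}\le Cs^{-1/4}\|f\|_{L^{3/2}}$. Proposition 3 and Lemma 4 therefore give the following bounds.

| | Operator | Spaces | Bound on $\mathcal U$ | $n$-th coefficient |
|---|---|---|---|---|
| (a) | $R/z$ | $V'\times Q\to V$ | $C(\tau s)^{-1}$ | $C$ |
| (b) | $R(\cdot,0)$ | $L^{3/2}\to V$ | $Cs^{-1/4}$ | $C\tau t_n^{-3/4}$ |
| (c) | $R$ | $V'\times Q\to L^3$ | $Cs^{-1/4}$ | $C\tau t_n^{-3/4}$ |
| (d) | $R$ | $V'\times Q\to L^2$ | $Cs^{-1/2}$ | $C\tau t_n^{-1/2}$ |

For $a,b\in[0,1)$, comparison with an integral gives
$$\tau\sum_{j=0}^nt_{n-j}^{-a}t_j^{-b}\le Ct_n^{1-a-b}. \tag{17}$$
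We also use the standard weakly singular Gronwall lemma for nonnegative sequences:
$$x_n\le Mt_n^{-b}+C\tau\sum_{0\le j<n}t_{n-j}^{-3/4}x_j\ \text{ for all }n\quad\Longrightarrow\quad x_n\le C'Mt_n^{-b}. \tag{18}$$
To prove it, substitute the inequality into itself three times. By (17) the kernel becomes bounded, and the ordinary Gronwall lemma applies.

### Step 1: a comparison sequence

Let $(\tilde u,\tilde p)(t)\in V\times Q$ be the Stokes projection of $(u,p)(t)$:
$$\nu(\nabla(\tilde u-u),\nabla v)-(\tilde p-p,\operatorname{div}v)=0\quad(v\in V),\qquad D\tilde u=0 .$$
Lemma 1 implies the usual inf-sup condition. So this projection is bounded and quasi-optimal, and it commutes with $\partial_t$. Thus
$$\|\nabla\partial_t^j(u-\tilde u)\|+\|\partial_t^j(p-\tilde p)\|\le CE\qquad(j=0,1,2).$$

Put $\psi^n=u^n-\tilde u(t_n)$ for $-k\le n<0$, and define $\psi^n$ for $n\ge0$ by $\partial_\tau\psi^n=0$. Then $D\psi^n=0$. The increments satisfy $\tilde\delta(\zeta)(z\psi)^n=0$, and $\tilde\delta$ has no zero in the closed disc. Hence, for some $\vartheta\in(0,1)$ depending only on $\delta$,
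$$\|\nabla(z\psi)^n\|\le CE\vartheta^n,\qquad\|\nabla\psi^n\|\le CE .$$

Put $U^n=\tilde u(t_n)+\psi^n$ and $e^n=u^n-U^n$, so that $e^n=0$ for $n<0$. Put $\eta^n=p_*^n-\tilde p(t_n)$ for $n\ge0$, and $\eta^n=0$ for $n<0$.

Since $DU^n=0$, we have $\chi=-(N\partial_\tau+\nu)De$. By (1) and (5)–(7), $(e,\eta)$ solves (10) with right sides $f_1+f_2$ and $g$, where for $n\ge0$
$$
\begin{aligned}
f_1^n&=u_t(t_n)-\partial_\tau\tilde u(t_n)-\nu A\psi^n+B(u(t_n),u(t_n))-B(\hat U^n,\hat U^n),\\
f_2^n&=-B(\hat U^n,\hat e^n)-B(\hat e^n,\hat U^n)-B(\hat e^n,\hat e^n),\\
g^n&=-z^q\tilde p(t_n)-\sum_{n<j\le q}(-1)^j\binom qj\bigl(p^{n-j}-\tilde p(t_{n-j})\bigr).
\end{aligned}
$$
These data are zero for $n<0$.

### Step 2: consistency

We claim that
$$\|(zf_1)^n\|_{-1}+\|(zg)^n\|\le CE(\tau+\vartheta^n)\qquad(n\ge0). \tag{19}$$
It suffices to show that each term is $O(E)$ and has increments $O(E(\tau+\vartheta^n))$ for $n\ge1$.

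- By Taylor's formula and (3), $u_t(t_n)-\partial_\tau u(t_n)$ and $z^q\tilde p(t_n)$ are $O(\tau^q)$, with increments $O(\tau^{q+1})$.
- The term $\partial_\tau(u-\tilde u)(t_n)$ is $O(E)$, with increments $O(\tau E)$.
- The term $\nu A\psi^n$ was estimated in Step 1.
- The sum in $g^n$ is $O(E)$ and vanishes for $n\ge q$.
- Put $\tilde e^n=u(t_n)-\hat U^n$, so that $\tilde e=z^qu+(1-z^q)(u-\tilde u-\psi)$. This sequence satisfies the required bounds in $H^1$. The convective part of $f_1$ equals $B(u,\tilde e)+B(\tilde e,u)-B(\tilde e,\tilde e)$, so (16) applies.

This proves (19). In particular $\sum_n(\|(zf_1)^n\|_{-1}+\|(zg)^n\|)\le CE$.

### Step 3: the velocity

Summation by parts in (14) gives
$$e=(R/z)(zf_1,zg)+R(f_2,0).$$
By (a) and (19), the first term is bounded in $H^1$ by $CE$.

Suppose $\|\nabla e^j\|\le1$ for $j<n$. By (16),
$$\|f_2^j\|_{L^{3/2}}\le C\sum_{i=1}^q\|\nabla e^{j-i}\|\qquad(j\le n).$$
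By (b), for every $l\le n$,
$$\|\nabla e^l\|\le CE+C\tau\sum_{0\le j<l}t_{l-j}^{-3/4}\|\nabla e^j\| .$$
Now (18) gives $\|\nabla e^n\|\le C_1E$, with $C_1$ independent of $n$. Taking $E_*=\min(1,1/C_1)$ closes the induction. Since $\|\nabla(U^n-u(t_n))\|\le CE$, the velocity estimate follows.

### Step 4: the pressure

Put $x_n=\tau^{-1}\|(ze)^n\|_{L^3}$. We have $\|\nabla(z\hat U)^n\|\le C(\tau+\vartheta^n)$ for $n\ge1$, and $f_2^0=0$. Step 3 and (16) therefore give
$$\|(zf_2)^n\|_{-1}\le CE(\tau+\vartheta^n)+C\tau\sum_{i=1}^qx_{n-i}. \tag{20}$$
Since $t_n/t_{n-j}\le1+j$, we also have
$$\sum_{j=0}^nt_{n-j}^{-a}(\tau+\vartheta^j)\le Ct_n^{-a}\qquad(0\le a<1).$$

Apply (c), (19) and (20) to the identity $ze=R(zf_1+zf_2,zg)$. This yields
$$x_n\le CEt_n^{-3/4}+C\tau\sum_{0\le j<n}t_{n-j}^{-3/4}x_j .$$
By (18), $x_n\le CEt_n^{-3/4}$. Insert this into (20), and apply (d) and (17) to the same identity:
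$$\tau^{-1}\|(ze)^n\|\le CE(t_n^{-1/2}+t_n^{-1/4}).$$
Because $\partial_\tau=\tilde\delta(\zeta)z/\tau$, it follows that $\|\partial_\tau e^n\|\le CEt_n^{-1/2}$.

The first equation of (10) and the inf-sup condition now bound $\eta^n$. Inequality (2) and Poincaré's inequality bound $\chi^n$. Together they give
$$\|\eta^n\|+\|\chi^n\|\le C\bigl(\|\partial_\tau e^n\|+\|\nabla e^n\|+\|f_1^n+f_2^n\|_{-1}\bigr)\le CEt_n^{-1/2}.$$
Finally, $p^n-p(t_n)=\eta^n+\chi^n+(\tilde p-p)(t_n)$. ∎

## 6. Proof of Theorem 3

Let $X=A^{-1}D^*$ and $S=DX=\operatorname{div}\Delta^{-1}\nabla$. The operator $S$ is bounded and self-adjoint on $L^2_0$. Costabel, Crouzeix, Dauge and Lafranche [CCDL, Theorem 3.3] proved that, on a polygon with an angle $\omega<\pi$, its essential spectrum contains
$$J_\omega=\Bigl(\frac12-\frac{\sin\omega}{2\omega},\ \frac12+\frac{\sin\omega}{2\omega}\Bigr).$$

**Lemma 5.** *Let $\mu\in J_\omega$, and let $\zeta_0$ be a zero of $b-(1-\mu)c$. For all $\tau,\nu>0$, the number $1/\zeta_0$ lies in the spectrum of the one-step map of the weak form. The same holds for (8) if $\Omega$ is convex.*

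*Proof.* Put $\theta=1-\mu\ne0$. Note that $\zeta_0\neq0$, since $b(0)>0=c(0)$. Each scheme is a recursion $\mathcal L(\zeta)x=0$, where $\mathcal L$ is an operator polynomial with $\mathcal L(0)$ invertible. Its one-step map is the companion operator of $\mathcal L$. So it suffices to show that $\mathcal L(\zeta_0)$ is not invertible.

*The weak form.* Apply $A^{-1}$ to the momentum equation. The maps $A^{-1}:H_0^1\to H_0^1$ and $ND:H_0^1\to L_0^2$ are compact. Hence
$$\mathcal L(\zeta_0)=c(\zeta_0)\begin{pmatrix}\nu\theta&-X\\ \nu\theta D&-\mu\end{pmatrix}+\text{compact}.$$
If $c(\zeta_0)=0$, this operator is compact. Otherwise, the Schur complement of the matrix is $S-\mu$, which is not Fredholm. In either case $\mathcal L(\zeta_0)$ is not invertible.

*The form (8).* On a convex polygon, $A^{-1}:L^2\to Z$ is bounded. So $X:W\to Z$ is bounded, and $A^{-1}$ is compact on $Z$. We have
$$\mathcal L(\zeta_0)=\tau^{-1}a(\zeta_0)A^{-1}+\nu c(\zeta_0)(\theta-XY).$$
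Suppose this operator is invertible. Then $c(\zeta_0)\ne0$, and $\theta-XY$ is Fredholm of index zero on $Z$. Since $\theta\neq0$, the same holds for $\theta-YX$ on $W$. From $\Delta Xr=\nabla r$ we get $YX=1-S$. Thus $S-\mu$ is Fredholm of index zero on $W$.

The same is then true of $S-\mu'$ for $\mu'$ near $\mu$. Since $S$ has at most countably many eigenvalues, we can choose such a $\mu'\in J_\omega$ that is not an eigenvalue. Then $K=(S-\mu')^{-1}$ is bounded on $W$ and symmetric for the $L^2$ inner product.

We now use the argument of Krein and Lax [La]. For $r\in W$ with $\|r\|=1$, repeated use of the Cauchy–Schwarz inequality gives
$$\|Kr\|^{2^j}\le\|K^{2^j}r\|\le\|K\|_{W\to W}^{2^j}\|r\|_{H^1}.$$
Letting $j\to\infty$ shows that $K$ is bounded in the $L^2$ norm. By density, $S-\mu'$ is bounded below on $L_0^2$. This is impossible, because $\mu'$ lies in the spectrum of the self-adjoint operator $S$. ∎

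Lemma 5 gives $\|G^n\|\ge|\zeta_0|^{-n}$. It remains to find, in each case, some $\mu\in J_\omega$ for which
$$\mu b+(1-\mu)(b-c)=0 \tag{21}$$
has a root with $|\zeta|<1$.

**Case 1.** The polynomial $b-c$ is nonzero, so $b-c=c_0z^l(1+O(z))$ with $c_0\ne0$ and $l\ge3$. By Rouché's theorem, as $\mu\downarrow0$ equation (21) has roots $z=\mu^{1/l}(z_j+o(1))$, where the $z_j$ are the $l$-th roots of $-b(1)/c_0$. One of the $z_j$ satisfies $|\arg z_j|\le\pi/3$. For small $\mu$, the corresponding root has $|1-z|<1$. Fix such a $\mu<1/2$. It belongs to $J_\omega$ for all small $\omega$.

**Case 2.** Take $\mu\in J_\omega$ with $\mu<1/2$. Then $z=(\mu/(1-\mu))^{1/q}e^{i\pi/q}$ solves (21). Since $|z|<1\le2\cos(\pi/q)$, we have $|1-z|<1$.

**Cases 3 and 4.** The schemes in [HS2, §3], with shift parameters 6 and 9, have
$$
\begin{aligned}
b&=21-35\zeta+15\zeta^2=1+5z+15z^2,& b-c&=21z^3,\\
b&=165-440\zeta+396\zeta^2-120\zeta^3=1+8z+36z^2+120z^3,& b-c&=165z^4 .
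\end{aligned}
$$
Put $x=(1-\mu)/\mu$ and $y=1/z-1/2$. Then $|\zeta|<1$ if and only if $\operatorname{Re}y>0$. Equation (21) becomes, respectively,
$$y^3+\tfrac{13}2y^2+\tfrac{83}4y+\tfrac{71}8+21x=0,$$
$$y^4+10y^3+\tfrac{99}2y^2+\tfrac{325}2y+\tfrac{1121}{16}+165x=0 .$$
Write $a_1,a_2,\dots$ for the coefficients after the leading one. The Hurwitz determinants are
$$a_1a_2-a_3=21(6-x),\qquad a_1a_2a_3-a_3^2-a_1^2a_4=825(57-20x).$$
They are nonnegative whenever all roots lie in the closed left half-plane. So there is a root with $|\zeta|<1$ when $\mu<1/7$ in the first case, and when $\mu<20/77$ in the second.

The interval $J_\omega$ contains such a $\mu$ when $\sin\omega/\omega>5/7$, respectively $\sin\omega/\omega>37/77$. Every triangle has an angle with $\sin\omega/\omega\ge3\sqrt3/(2\pi)>5/7$. A right angle gives $2/\pi>37/77$. ∎
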